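\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Uns}{\operatorname{Uns}}
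\newcommand{\LC}{\operatorname{LC}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\olog}{\omega_{\log}}

\begin{document}

\title{An openness theorem for log canonical foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the log canonical locus of a foliation of any rank on a normal
complex variety is Zariski open. This answers a question of Cascini and
Spicer. The proof combines a Monge--Amp\`ere estimate for tensor fields with
the boundedness of complements.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\sF$ be a foliation on a normal complex variety $X$, and let $\Delta$ be
an effective $\Q$-divisor with $K_{\sF}+\Delta$ $\Q$-Cartier. For a prime
divisor $E$ over $X$, write $a(E;\sF,\Delta)$ for its discrepancy, and put
$\epsilon(E)=0$ if $E$ is invariant and $\epsilon(E)=1$ if it is not. The pair
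$(\sF,\Delta)$ is \emph{log canonical at} $x\in X$ if
\[ a(E;\sF,\Delta)\ge-\epsilon(E) \]
whenever the centre of $E$ contains $x$. We show that \emph{the points where
$(\sF,\Delta)$ is log canonical form a Zariski open subset of $X$}.

For ordinary pairs this can be read off a log resolution, but no resolution
theorem is known for general foliations. The question is posed by Cascini and
Spicer in \cite{CS}, where the known cases are listed: foliations of rank one
(see \cite{MP}), foliations on threefolds, and algebraically integrable
foliations (see \cite{ACSS}). Here there is no condition on the dimension, the
rank, the leaves or the singularities of $X$.

Locally the pair is described by a contravariant tensor field $v$. Contracting
$v$ with logarithmic differentials gives every divisorial valuation a
\emph{weight} $w$, and log canonicity fails exactly along the valuations of
positive weight. We prove three facts about an arbitrary tensor field.
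\begin{enumerate}
\item It lifts without poles to a klt birational model of $X$.
\item At a klt point, if some valuation has positive weight, then so does a log
canonical place of a complement of bounded index.
\item On the log canonical places of a fixed pair, the weight has a concavity
property.
\end{enumerate}
The first fact reduces the problem to klt varieties. The other two allow us to
argue by generic limits, as was done for log canonical thresholds by de Fernex,
Ein and Musta\c{t}\u{a} \cite{dFM,dFEM1,dFEM2} and by Koll\'ar \cite{Kol}. The
use of Birkar's complements \cite{Bir} to control a family of valuations is due
to Xu \cite{Xu20}.

All three facts come from one inequality, Theorem~\ref{thm.inequality}. It is a
local relative of the positivity theorem of Campana and P\u{a}un \cite{CP}. As
in Guenancia's work on semistability \cite{Gue}, we apply the Bochner formula
to K\"ahler metrics on a resolution whose classes degenerate. The additional
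point is that the volume forms concentrate along prescribed valuations, so that
information on the weight passes from one valuation to another.

\begin{example}
Let $v=f\,\partial_1\wedge\cdots\wedge\partial_n$ on $\C^n$. The weight of a
divisor $E$ is $\ord_E(f)$ minus the log discrepancy of $E$, so the centres of
positive weight fill the non-lc locus of $(\C^n,\divi f)$. If instead $v$ is a
vector field without divisorial zeros, they fill the set of zeros of $v$ with
nilpotent linear part \cite{MP}.
\end{example}

\medskip
\noindent\textbf{Conventions and notation.}
For singularities of pairs we follow \cite{KM}. A \emph{valuation} on $X$ is a
positive rational multiple of $\ord_E$, where $E$ is a prime divisor on a
proper birational model of $X$. If $K_X$ is $\Q$-Cartier, $A(\xi)$ is the log
discrepancy of $\xi$, extended by homogeneity. We write
$dd^c=i\partial\bar\partial$.

\section{Weights associated with tensor fields}\label{sec.weights}

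Let $X$ be a normal variety of dimension $n$. A \emph{tensor field of order}
$N\ge1$ is a nonzero section $v\in H^0(X_{\reg},T_X^{\otimes N})$.

\begin{definition}\label{def.weight}
The \emph{weight} of a valuation $\xi$ is
\[ w(\xi)=\min\bigl\{\xi\bigl(v(d\log g_1,\dots,d\log g_N)\bigr)\mid
g_1,\dots,g_N\in\C(X)^*\bigr\}. \]
The \emph{unstable locus} $\Uns(v)\subseteq X$ is the union of the (closed)
centres of the valuations of positive weight.
\end{definition}

The forms $d\log g$ generate $\Omega^1(\log E)$ at the generic point of $E$.
Hence $w(\ord_E)$ is the order along $E$ of $v$, seen as a rational section of
$T(-\log E)^{\otimes N}$. In particular it is an integer.

Let $y_1,\dots,y_n$ be local coordinates on a smooth model, and write
\[ v=\sum_I v_I\,(y_{i_1}\partial_{i_1})\otimes\cdots\otimes
(y_{i_N}\partial_{i_N}). \]
If $\xi$ is monomial in these coordinates, then
\begin{equation}\label{eq.monomial}
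w(\xi)=\min_I\xi(v_I).
\end{equation}
Indeed $\xi(y_i\partial_ig)\ge\xi(g)$ for every $g$, and
$v_I=v(d\log y_{i_1},\dots,d\log y_{i_N})$. So $w$ is rational and piecewise
linear, with finitely many pieces, on each cone of monomial valuations.

\begin{lemma}\label{lem.points}
A closed point $x$ belongs to $\Uns(v)$ if and only if it is the centre of a
valuation of positive weight.
\end{lemma}

\begin{proof}
Suppose that $w(\ord_E)>0$ and that the centre of $E$ contains $x$. Choose a
smooth model on which $E$ and the poles of $v$ have simple normal crossings,
and a closed point of $E$ over $x$. In suitable coordinates there we have
$E=\{y_1=0\}$, and every $v_I$ is a regular multiple of
$y_1(y_2\cdots y_n)^{-c}$ for some $c$. By \eqref{eq.monomial}, the monomial
valuation with weights $(l,1,\dots,1)$ has positive weight for $l\gg0$. Its
centre on $X$ is $x$. The converse is clear.
\end{proof}

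\section{An inequality from K\"ahler geometry}\label{sec.kaehler}

In this section $X$ is normal and affine, and $v$ is a tensor field of order
$N$. Let $\sigma\ne0$ be a rational $m$-canonical form, and let $h\ne0$ be a
regular function such that $h\sigma$ is regular on $X_{\reg}$. Define two
homogeneous functions on valuations by
\[ a(\ord_E)=1+\frac1m\ord_E(\sigma),\qquad
u(\xi)=w(\xi)+\frac Nm\,\xi(h). \]
Given valuations $\nu_1,\dots,\nu_p$, with $0\le p\le2$, put
\begin{equation}\label{eq.filtration}
\fa_k=\{f\in\Oh(X)\mid\nu_j(f)\ge k\text{ for all }j\},\qquad
z(\xi)=\inf_{k\ge1}\frac{\xi(\fa_k)}{k}.
\end{equation}
The infimum is also the limit as $k\to\infty$. For $p\ge1$ we have
$\xi(f)\ge z(\xi)\min_j\nu_j(f)$ for all $f\in\Oh(X)$. For $p=0$ we have $z=0$.

\begin{theorem}\label{thm.inequality}
Assume that $a(\xi)\ge0$ for every valuation $\xi$ on $X$, and that
$u(\nu_j)\ge1$ for $j=1,\dots,p$. Then every valuation $\mu$ on $X$ satisfies
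\[ u(\mu)+Na(\mu)\ge z(\mu). \]
\end{theorem}

The proof takes the rest of the section. By homogeneity we may assume
$z(\mu)\le1$. If $p=2$ and one of the $\nu_j$ is at least the other on all of
$\Oh(X)$, we discard the larger one, which does not change $\fa_k$. The
\emph{logarithmic order} of a rational $n$-form $\tau$ along $E$ is
$1+\ord_E(\tau)$.

\begin{lemma}\label{lem.forms}
There are integers $k_0\ge1$, $b\ge0$ and regular $n$-forms
$\tau_1,\dots,\tau_p$ on $X_{\reg}$ with the following property. If $k_0$
divides $k$, then $\nu_j(\fa_k)=k$, and the logarithmic order of $\tau_j$ along
any divisor $E$ over $X$ is at least $b\ord_E(\fa_k)/k$. Equality holds exactly
when $\ord_E$ is proportional to $\nu_j$.
\end{lemma}

\begin{proof}
Fix $j$. Choose units $g_1,\dots,g_{n-1}$ of the valuation ring of $\nu_j$
whose residues are algebraically independent. Write $g_i=f_i/f_0$ with
$f_i\in\Oh(X)$ and $\nu_j(f_0)$ a positive integer $k_0$. We may assume that all
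$f_i$ lie in $\fa_{k_0}$: if $p=2$, multiply them by a high power of a function
on which $\nu_j$ is smaller than the other valuation.

The form $\tau=d\log f_0\wedge\cdots\wedge d\log f_{n-1}$ has nonnegative
logarithmic order along every $E$. Suppose that this order is zero and that the
numbers $\ord_E(f_i)$ are all equal. Then they are positive and the $g_i$ are
algebraically independent on $E$. So $\ord_E$ restricts on
$\C(f_0,\dots,f_{n-1})$ to a multiple of the order at the origin. Only finitely
many $E$ do this, because $\C(X)$ is a finite extension of that field.

For each such $E$ not proportional to $\nu_j$, choose $g$ with $\nu_j(g)=0$ and
$\ord_E(g)\ne0$. Write $g=f'/f''$ as above, and add $f'$ and $f''$ to the list
of the $f_i$. After raising the functions to suitable powers and repeating some
of them, we have $l$ elements $f_i\in\fa_{k_0}$ with $\nu_j(f_i)=k_0$, where
$l$ and $k_0$ do not depend on $j$. Put $\tau_j=(\prod_if_i)\tau$ and $b=lk_0$.
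The assertions follow from $\ord_E(f_i)\ge k_0\ord_E(\fa_k)/k$.
\end{proof}

Fix a multiple $k$ of $k_0$ and generators $e_1,\dots,e_q$ of $\fa_k$. Let
$\bar X$ be the normalization of a projective closure of $X$, and let
$x_0\in H^0(\bar X,\Oh(1))$ define the divisor at infinity. Choose a log
resolution $\pi\colon Y\to\bar X$ and a simple normal crossing divisor
$B=\sum E_i$ on $Y$ such that:
\begin{itemize}
\item $B$ contains the exceptional locus, the divisors of $\mu$ and of the
$\nu_j$, and the zeros and poles of $x_0,h,\sigma,\tau_j,e_i$;
\item the fractional ideal $(e_1,\dots,e_q)\Oh_Y$ is invertible;
\item $-D$ is $\pi$-ample for some effective exceptional divisor $D$.
\end{itemize}
Such a $Y$ is obtained by blowing up centres lying over subsets of codimension
at least two. The support of $D$ is the exceptional locus.

Let $\theta_0\ge0$ be the pull-back of the Fubini--Study form. Choose sections
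$s_i$ defining the $E_i$, and metrics with $|s_i|\le1$. For a real divisor
$P=\sum p_iE_i$ put $\lambda_P=\sum p_i\log|s_i|^2$, and let
$\lambda=\lambda_B$. Give $\Oh(D)$ a metric with curvature $\alpha$ such that
$d_0\theta_0-\alpha$ is K\"ahler for some $d_0$, and such that
$\ell=\log|s_D|^2\le0$. Fix a small $\gamma>0$ and a K\"ahler form $\omega_Y$
with $d_0\theta_0+dd^c(\ell+\gamma\lambda)\ge2\omega_Y$ on $Y\setminus B$. Set
$G=D+\gamma B$. The form
\[ \olog=\omega_Y+\sum_i i\,\partial\log|s_i|^2\wedge\bar\partial\log|s_i|^2 \]
is a smooth Hermitian metric on $T_Y(-\log B)$. For all small $\varepsilon>0$,
differentiation gives, on $Y\setminus B$,
\begin{equation}\label{eq.zeta}
d_0\theta_0+dd^c\zeta\ge\varepsilon^2e^{\varepsilon\lambda}\olog,
\qquad\text{where }\ \zeta=\ell+\gamma\lambda+\sum_i|s_i|^{2\varepsilon}.
\end{equation}

Let $\xi=r\ord_E$ be one of $\mu,\nu_1,\dots,\nu_p$. Fix a small chart at a
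general point of $E$, in which $B=E=\{y_1=0\}$. For $t\gg0$ put
\[ R_\xi(t)=\{\,1<e^{rt}|y_1|^2<4,\ \ |y_2|,\dots,|y_n|<1\,\}. \]
In the rescaled coordinates $(e^{rt/2}y_1,y_2,\dots,y_n)$ this is a fixed
domain. On it $\olog$ is uniformly equivalent to the Euclidean metric, and
$\lambda_P=-t\xi(P)+O(1)$. When we use interior estimates we shrink this domain
slightly without changing its name.

\begin{lemma}\label{lem.twoconstants}
Let $\theta$ be a positive integral multiple of $\theta_0$, and let
$C,\eta>0$. There is a constant $C'$ such that, for $t\gg0$, every $\theta$-psh
function $\varphi$ with $\varphi\le C$ on $Y$ and $\varphi\le-t+C$ on each
$R_{\nu_j}(t)$ satisfies
\[ \varphi\le-t(z(\mu)-\eta)+C'\quad\text{on }R_\mu(t). \]
\end{lemma}

\begin{proof}
We may assume $p\ge1$. Let $L$ be the multiple of $\pi^*\Oh(1)$ with curvature
$\theta$. By the Ohsawa--Takegoshi theorem, as used in Demailly's approximation
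\cite{Dem}, there are an ample line bundle $L'$ and a constant $C_0$ with this
property: for every $l\ge1$ and every $y$ with $\varphi(y)>-\infty$, some
$s\in H^0(Y,lL+L')$ has
\[ |s(y)|^2=e^{l\varphi(y)},\qquad\int_Y|s|^2e^{-l\varphi}\omega_Y^n\le C_0. \]
Fix a nonzero section $s'$ of $\pi^*\Oh(d')-L'$ for some $d'$. Both $L'$ and
$s'$ depend only on $Y$. Our chart is general, so
$\log|s'|^2=-t\mu(s')+O(1)$ on $R_\mu(t)$.

The product $ss'$ lies in $H^0(Y,lL+\pi^*\Oh(d'))$, a finite dimensional
subspace of $\Oh(X)$. As $p\le2$, this space has a basis $(f_i)$ adapted to the
filtrations of all the $\nu_j$. Write $ss'=\sum c_if_i$. In what follows $C_l$
denotes constants independent of $t$, $y$ and $\varphi$.

From $\varphi\le C$ we get $|c_i|^2\le C_l$. The squared $L^2$ norm of $ss'$ on
$R_{\nu_j}(t)$, in rescaled coordinates, is at most $C_le^{-(l-r_0)t}$, where
$r_0$ depends only on the $\nu_j$. In these coordinates the functions
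$e^{t\nu_j(f_i)/2}f_i$ converge uniformly to the initial terms of the $f_i$,
which are linearly independent. With $m_i=\min_j\nu_j(f_i)$, it follows that
\[ |c_i|^2\le C_l\exp\bigl(-t\max(0,\,l-r_0-m_i)\bigr). \]
We have $\mu(f_i)\ge z(\mu)m_i$ and $z(\mu)\le1$. Hence
$|ss'|^2\le C_le^{-tz(\mu)(l-r_0)}$ on $R_\mu(t)$. For $y\in R_\mu(t)$ this gives
\[ l\varphi(y)\le-t\bigl(z(\mu)(l-r_0)-\mu(s')\bigr)+C_l, \]
and it suffices to take $l$ large.
\end{proof}

From now on the norms of $e_i,v,h,\sigma,\tau_j$ are multiplied by powers of
$|x_0|$, large enough that there are no poles at infinity. Orders along the
$E_i$ include these factors. Nothing changes for valuations on $X$. Fix
$0<\eta<1$, and define divisors supported on $B$ by their coefficients:
\begin{align*}
Z&:\ \tfrac1k\min_i\ord(e_i),\\
V&:\ (\text{order of $v$ in }T_Y(-\log B)^{\otimes N})+\tfrac Nm\ord(h),\\
P_0&:\ 1+\tfrac1m\ord(\sigma)+\eta\,(\text{coefficient of }G),\\
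P_j&:\ 1+\ord(\tau_j)-b\,(\text{coefficient of }Z),\qquad 1\le j\le p.
\end{align*}
We take the powers of $|x_0|$ for $\sigma$ and $\tau_j$ so large that
$P_0,\dots,P_p$ have coefficients at least $1$ at infinity.

All coefficients of $P_0$ are positive, because $a\ge0$. By
Lemma~\ref{lem.forms} the same holds for $P_j$, except on the divisor of
$\nu_j$. There the coefficient of $P_j$ is zero, and $V\ge Z$ because
$u(\nu_j)\ge1$. So we can choose $Q\ge3N$ with
\begin{equation}\label{eq.Q}
V+QP_j\ge Z\qquad(0\le j\le p).
\end{equation}
Put $\beta=1/(Q+N)$, and fix $\varepsilon$ in \eqref{eq.zeta} with
$n\varepsilon\le\beta\eta\gamma$. Then
\begin{equation}\label{eq.eps}
\eta\zeta-\frac{n\varepsilon}{\beta}\lambda\quad\text{is bounded above.}
\end{equation}
For $t\gg0$ define
\begin{gather*}
\chi=\frac1k\log\Bigl(\sum_i|e_i|^2+e^{-kt}\Bigr),\qquad
\rho=\chi+\eta\zeta,\\
\Theta=|\sigma|^{2/m}e^{\eta(\ell+\gamma\lambda)}
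+e^{-b\chi}\sum_{j=1}^p|\tau_j|^2.
\end{gather*}
Here $|\sigma|^{2/m}$ and $|\tau_j|^2$ are regarded as volume forms, so
$\Theta$ is a smooth positive volume form on $Y\setminus B$.

The letters $C$ and $c$ will denote positive constants that do not depend on
$t$ or on the parameter $\delta$ introduced below. We have
$\lambda_Z-C\le\chi\le C$, and therefore
\begin{equation}\label{eq.Theta}
\Theta\le C\max_{0\le j\le p}e^{\lambda_{P_j}}\,\olog^n\le C\olog^n.
\end{equation}
A sum of functions with psh logarithm has psh logarithm. Hence, on
$Y\setminus B$,
\begin{equation}\label{eq.curv}
dd^c\chi\ge-C\theta_0,\qquad dd^c\log\Theta\ge-b\,dd^c\chi-C\theta_0.
\end{equation}
Let $\theta=d\theta_0$, where the integer $d$ is large compared with $d_0$, $N$,
$b$, the constants in \eqref{eq.curv} and the exponents of $|x_0|$. By
\eqref{eq.zeta},
\begin{equation}\label{eq.rho}
\theta+dd^c\rho\ge c\,e^{\varepsilon\lambda}\olog.
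\end{equation}

We use the following form of Yau's theorem \cite{Yau}. Let $\omega_1$ be a
K\"ahler form on $Y$. Let $\psi^\pm$ be quasi-psh and smooth off $B$, with
$e^{-\psi^-}\in L^{1+c}$. Then the equation
\[ (\omega_1+dd^c\psi)^n=e^{\beta\psi+\psi^+-\psi^-}\omega_Y^n \]
has a bounded $\omega_1$-psh solution \cite[Theorem~4.1]{EGZ}. Moreover
$\omega_1+dd^c\psi$ is bounded by a multiple of $e^{-\psi^-}\omega_Y$, see
\cite{Pau} and \cite[Appendix~B]{BBEGZ}, and by Evans--Krylov theory it is a
smooth K\"ahler form off $B$.

We apply this with $\omega_1=\theta-\delta\alpha$, where $0<\delta<\eta$, and
with the measure $e^{\beta(\delta\ell-\chi)}\Theta$. The forms $\tau_j$ have no
poles on $Y$. So we can take $\psi^-=\sum_i\max(0,1-p_i)\log|s_i|^2$, where the
$p_i>0$ are the coefficients of $P_0$. The function $\varphi=\psi+\delta\ell$ is
$\theta$-psh on $Y$. On $Y\setminus B$ we obtain a K\"ahler form
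\begin{equation}\label{eq.MA}
\omega=\theta+dd^c\varphi,\qquad\omega^n=e^{\beta(\varphi-\chi)}\Theta.
\end{equation}

\begin{lemma}\label{lem.potential}
We have $\rho-C\le\varphi\le C$ on $Y\setminus B$, and
$\varphi\le-t(z(\mu)-\eta)+C$ on $R_\mu(t)$.
\end{lemma}

\begin{proof}
The function $\varphi-\rho$ tends to $+\infty$ along $B$. At a minimum point
$\omega\ge\theta+dd^c\rho$. There \eqref{eq.Theta}, \eqref{eq.rho} and
\eqref{eq.MA} give $\beta(\varphi-\chi)\ge n\varepsilon\lambda-C$. By
\eqref{eq.eps} the minimum is at least $-C$.

The total mass of $\omega^n$ is at most $C$. On a fixed ball disjoint from $B$,
this bounds the integral of $e^{\beta\varphi}$. The submean inequality bounds
$\varphi$ on a smaller ball, and then $\varphi\le C$ on $Y$ by compactness of
normalized $\theta$-psh functions. On $R_{\nu_j}(t)$ we have $\chi=-t+O(1)$ and
$\Theta\ge c\,\olog^n$. The same argument in rescaled coordinates gives
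$\varphi\le-t+C$ there. Now apply Lemma~\ref{lem.twoconstants}.
\end{proof}

Put $C_1=N(b+1)+1$. This number does not depend on $k$. On $Y\setminus B$
consider
\[ H=\log|v|^2_\omega+\frac Nm\log|h|^2+(\eta\zeta-\varphi)+C_1(\rho-\varphi). \]

\begin{lemma}\label{lem.bochner}
There is a constant $M$, independent of $t$ and $\delta$, such that
$\tr_\omega dd^cH\ge1$ wherever $H>M$.
\end{lemma}

\begin{proof}
By \eqref{eq.curv} and \eqref{eq.MA},
\[ \Ric(\omega)\le S:=\beta\theta+(b+1)(dd^c\chi+C\theta_0)+C\theta_0, \]
and $S\ge0$. Away from the zeros of $v$, the Bochner formula for a holomorphic
section of $T^{\otimes N}$ gives
$\tr_\omega dd^c\log|v|^2_\omega\ge-N\tr_\omega S-C\tr_\omega\theta_0$. The last
term accounts for the power of $|x_0|$. Since $N\beta\le1/4$ and $d$ is large,
\[ \tr_\omega dd^c\Bigl(\log|v|^2_\omega+\frac Nm\log|h|^2+N(b+1)\chi\Bigr)
\ge-\frac12\tr_\omega\theta. \]
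The function $H$ is the sum of the function in parentheses, of
$C_1(\eta\zeta-\varphi)$ and of $\rho-\varphi$. We have
$\tr_\omega dd^c(\eta\zeta-\varphi)\ge\frac12\tr_\omega\theta-n$. Hence
\[ \tr_\omega dd^cH\ge\tr_\omega(\theta+dd^c\rho)-n(C_1+1). \]

It remains to bound $H$ at a point where the right hand side is less than $1$.
At such a point $\omega\ge c\,e^{\varepsilon\lambda}\olog$, by \eqref{eq.rho}.
Let $J=\log(\omega^n/\olog^n)$. Then
$\omega\le Ce^{J-n\varepsilon\lambda}\olog$. By \eqref{eq.Theta} there is an
index $j$ with
\[ n\varepsilon\lambda-C\le J\le\beta(\varphi-\chi)+\lambda_{P_j}+C. \]
Also $\lambda_{P_j}\le0$, and \eqref{eq.Q} gives
$\lambda_V\le\chi-Q\lambda_{P_j}+C$. Therefore
\begin{align*}
\log|v|_\omega^2+\frac Nm\log|h|^2
&\le\lambda_V+N(J-n\varepsilon\lambda)+C\\
&\le\chi+(Q+N)\bigl(\beta(\varphi-\chi)-n\varepsilon\lambda\bigr)+C\\
&=\varphi-\frac{n\varepsilon}{\beta}\lambda+C.
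\end{align*}
By \eqref{eq.eps} and Lemma~\ref{lem.potential}, $H\le C$ at this point.
\end{proof}

The function $H$ may be unbounded along $D$, so the maximum principle does not
apply. The next estimate replaces it.

\begin{lemma}\label{lem.flux}
We have $\int_{\{H>M+1\}}\omega^n\le C\delta$.
\end{lemma}

\begin{proof}
Recall that $\omega$ is bounded by a multiple of $e^{-\psi^-}\omega_Y$. Along a
nonexceptional component of $B$ the tensor $v$ has no pole, and the coefficient
of $\psi^-$ is at most $\frac1m\ord(h)$, because $h\sigma$ is regular. So there
is $C_2$, independent of $t$ and $\delta$, such that $H+C_2\ell$ is bounded
above. The bound itself may depend on $t$ and $\delta$.

Let $\kappa$ be a smooth convex function that vanishes on $(-\infty,M]$ and has
slope $1$ on $[M+1,\infty)$. By Lemma~\ref{lem.bochner},
$\tr_\omega dd^c\kappa(H)$ is nonnegative, and it is at least $1$ on
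$\{H>M+1\}$. For $\eta'>0$ the smooth function
$\Psi=\kappa(H)+C_2\ell+\eta'\lambda$ tends to $-\infty$ along $B$. If $-R$ is
a regular value, Stokes' theorem gives
\[ \int_{\{\Psi>-R\}}dd^c\Psi\wedge\omega^{n-1}\le0. \]
Off $B$, the forms $dd^c\ell=-\alpha$ and $dd^c\lambda$ are restrictions of
smooth forms on $Y$. Let $R\to\infty$, and then $\eta'\to0$. Since $\psi$ is
bounded, its Bedford--Taylor products put no mass on $B$. We obtain
\[ \int_{\{H>M+1\}}\omega^n\le
nC_2\int_Y\alpha\wedge(\theta-\delta\alpha)^{n-1}. \]
Finally $\int_Y\alpha\wedge\theta^{n-1}=0$, because $D$ is exceptional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.inequality}]
We work on $R_\mu(t)$, in rescaled coordinates. By Lemma~\ref{lem.potential}
and \eqref{eq.MA},
\begin{equation}\label{eq.det}
\omega^n\ge c\,e^{-t(a(\mu)+2\eta\mu(G))}\olog^n,\qquad|\varphi|\le Ct.
\end{equation}
Integrating $dd^c\varphi$ against a cut-off function shows that the Euclidean
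trace of $\omega$ has integral at most $Ct$. So $\omega\le Ct\,\olog$ on at
least half of the domain, measured by Lebesgue measure. For fixed $t$, the
Lebesgue measure of $\{H>M+1\}$ in the domain tends to zero with $\delta$, by
\eqref{eq.det} and Lemma~\ref{lem.flux}.

Thus for every large $t$ there are $\delta$ and a point of $R_\mu(t)$ at which
$H\le M+1$ and $\omega\le Ct\,\olog$. At this point \eqref{eq.det} bounds the
least eigenvalue of $\omega$ from below. The chart is general, so
$\log|v|^2_{\olog}=-tw(\mu)+O(1)$. It follows that
\[ \log|v|^2_\omega+\frac Nm\log|h|^2\ge
-t\bigl(u(\mu)+Na(\mu)+2N\eta\mu(G)\bigr)-C\log t. \]
The rest of $H$ equals $(C_1+1)(\eta\zeta-\varphi)+C_1\chi$. By
Lemma~\ref{lem.potential} it is at least
\[ t(C_1+1)\bigl(z(\mu)-\eta-\eta\mu(G)\bigr)-tC_1\frac{\mu(\fa_k)}k-C. \]
Divide the inequality $H\le M+1$ by $t$, let $t\to\infty$, and then let
$\eta\to0$. Since $G$ does not depend on $\eta$, we get
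\[ u(\mu)+Na(\mu)\ge(C_1+1)z(\mu)-C_1\frac{\mu(\fa_k)}k. \]
The theorem follows by letting $k\to\infty$.
\end{proof}

\begin{corollary}\label{cor.model}
There is a projective birational morphism $X'\to X$, with $X'$ klt, such that
$v$ is regular on $X'_{\reg}$.
\end{corollary}

\begin{proof}
Let $X_1\to X$ be a projective log resolution with reduced exceptional divisor
$E$, and fix a rational number $0<s<1/N$. By \cite{BCHM} the klt pair
$(X_1,(1-s)E)$ has a $\Q$-factorial minimal model $(X',(1-s)E')$ over $X$. In
particular $X'$ is klt. By the base point free theorem, $m(K_{X'}+(1-s)E')$ is
globally generated for some $m$. Let $\sigma$ be a general section.

The form $\sigma$ is also a section of $m(K_{X_1}+(1-s)E)$. So it is regular on
$X_{\reg}$, and $a\ge0$. For every component $F$ of $E'$ we have
$a(\ord_F)=s$. Theorem~\ref{thm.inequality}, with $h=1$ and $p=0$, gives
$w(\ord_F)\ge-Ns>-1$. As $w(\ord_F)$ is an integer, it is nonnegative. Hence
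$v$ has no pole along $F$.
\end{proof}

\section{Weights of log canonical places}\label{sec.places}

In this section $X$ is affine and klt, $x\in X$ is a closed point with maximal
ideal $\fm$, and a multiple of $K_X$ is trivial. We shrink $X$ around $x$ when
needed. Suppose that $\sigma_0$ generates $\Oh(mK_X)$ and that
$(X,\frac1m\divi h)$ is lc. Then Theorem~\ref{thm.inequality} applies to
$\sigma=\sigma_0/h$, and $a(\xi)=A(\xi)-\xi(h)/m$. The \emph{lc places} of the
pair are the valuations with $a=0$.

The following lemma is the uniform approximation argument of Ein, Lazarsfeld
and Smith \cite{ELS}.

\begin{lemma}\label{lem.uniform}
Let the valuations $\nu_j$ in \eqref{eq.filtration} have centre $x$. There is a
constant $e$ such that, for all $k\ge1$ and all valuations $\xi$,
\[ z(\xi)\ge\frac{\xi(\fa_k)-eA(\xi)}k. \]
\end{lemma}

\begin{proof}
Let $J_s$ be the asymptotic multiplier ideal of $\fa_\bullet$ with exponent
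$s$, and fix an integer $e_0\ge\max_jA(\nu_j)$. Then $\fa_s\subseteq J_s$ and
$J_{k+e_0}\subseteq\fa_k$. Takagi's subadditivity theorem \cite{Tak} gives
$\fd J_{s+s'}\subseteq J_sJ_{s'}$, where $\fd$ is the Jacobian ideal of $X$.
Thus $\fd^{\,l-1}\fa_{l(k+e_0)}\subseteq\fa_k^l$ for all $l$, and so
\[ (k+e_0)z(\xi)\ge\xi(\fa_k)-\xi(\fd). \]
Since $X$ is klt, both $\xi(\fd)$ and $z(\xi)\le\xi(\fa_1)$ are bounded by a
fixed multiple of $A(\xi)$.
\end{proof}

A \emph{Koll\'ar component} over $x$ is a prime divisor $S$ which is the fibre
over $x$ of a projective birational morphism $X'\to X$, an isomorphism off $x$,
such that $(X',S)$ is plt and $-S$ is $\Q$-Cartier and relatively ample. We need
two known results.
\begin{itemize}
\item The log canonical threshold of an $\fm$-primary ideal is computed by a
Koll\'ar component; see \cite[Lemma~1]{Xu14} and \cite{LX}.
\item There is an integer $m_0$, depending only on $n$, such that every
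Koll\'ar component over $x$ is an lc place of a pair $(X,\Gamma)$ which is lc
near $x$ and has $m_0(K_X+\Gamma)\sim0$ there. This is
\cite[Theorem~1.8]{Bir} applied to $(X',S)\to X$, as in \cite{Xu20}.
\end{itemize}
From now on $m$ is a fixed multiple of $m_0$ with $mK_X\sim0$. It does not
depend on $x$. If $(X,\frac1m\divi h)$ is lc near $x$, we write
\[ \LC_x(h)=\{\xi\mid\xi(\fm)=1,\ A(\xi)=\xi(h)/m\}. \]

\begin{proposition}\label{prop.complement}
If $x\in\Uns(v)$, then some Koll\'ar component over $x$ has positive weight.
Consequently there is $h\in\Oh(X)$ such that $(X,\frac1m\divi h)$ is lc near
$x$ and $\LC_x(h)$ contains a valuation of positive weight.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem.points} there is $\nu$ with centre $x$ and $w(\nu)>0$. Let
$\fa_k$ be its valuation ideals, and put $c_k=k\lct(\fa_k)\le A(\nu)$. Choose a
Koll\'ar component computing $\lct(\fa_k)$. Normalize its valuation $\mu$ by
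$\mu(\fa_k)=k$, so that $A(\mu)=c_k$.

Let $\Gamma=\frac{c_k}{kl}\sum_{i=1}^l\divi(f_i)$, with $l\gg0$ and
$f_i\in\fa_k$ general. Then $(X,\Gamma)$ is lc, $\mu(\Gamma)=c_k$ and
$\nu(\Gamma)\ge c_k$. Apply Theorem~\ref{thm.inequality} to this pair, with a
suitable index in place of $m$ and with $\nu_1=\nu/(w(\nu)+Nc_k)$. Together
with Lemma~\ref{lem.uniform} for $\nu$, it gives
\[ w(\mu)+Nc_k\ge\Bigl(1-\frac{ec_k}k\Bigr)\bigl(w(\nu)+Nc_k\bigr). \]
The $c_k$ are bounded, so $w(\mu)>0$ for $k\gg0$. The second assertion follows
from Birkar's theorem quoted above.
\end{proof}

The number $\xi(h)$ is not bounded a priori for the valuation just found. The
next proposition lets us move to a prescribed value of $\xi(h)$.

\begin{proposition}\label{prop.concave}
Let $(X,\frac1m\divi h)$ be lc near $x$. Let $\nu_1,\nu_2\in\LC_x(h)$ and let
$M$ be an integer, with
\[ \nu_1(h)<M<\nu_2(h),\qquad w(\nu_1)\le0<w(\nu_2). \]
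Then there is $\mu\in\LC_x(h)$ with $\mu(h)=M$ and $w(\mu)>w(\nu_1)$.
\end{proposition}

\begin{proof}
Lower slightly the line through the two points $(\nu_j(h),w(\nu_j))$. This
gives rational numbers $q,s>0$ with
\[ q\nu_j(h)-s<w(\nu_j)\quad(j=1,2),\qquad qM-s>w(\nu_1). \]
Put $c=2N/m$ and $u(\xi)=w(\xi)+c\,\xi(h)$. This is the function $u$ of
Theorem~\ref{thm.inequality} for the form $\sigma_0/h$ and the function $h^2$.
The case $p=0$ of that theorem, for the function $h$, shows that $u(\nu_j)>0$.
Let $\fa_k$ be the ideals \eqref{eq.filtration} of the two valuations
$\nu_j/u(\nu_j)$. By Theorem~\ref{thm.inequality} and Lemma~\ref{lem.uniform},
\begin{equation}\label{eq.majorant}
u(\mu)\ge\frac{\mu(\fa_k)-eA(\mu)}k\qquad\text{for all }\mu\in\LC_x(h).
\end{equation}
Fix $k$ with $qM-s-eM/(mk)>w(\nu_1)$, and put
\[ g(\xi)=\frac{\xi(\fa_k)/k+s\,\xi(\fm)}{m(c+q)}. \]
Since $\nu_j(\fa_k)\ge ku(\nu_j)$, we have $g(\nu_j)>A(\nu_j)$.

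Take a log resolution $Y\to X$ of $(h)$, $\fm$, $\fa_k$ and $(h)+\fm^M$ which
carries the divisors of $\nu_1$ and $\nu_2$. Let $E_i$ be the components of the
resulting normal crossing divisor. General elements of $\fa_k$ and $\fm$ give an
effective $\Q$-Cartier divisor $\Gamma$ with
$\ord_{E_i}(\Gamma)=g(\ord_{E_i})$, whose mobile part on $Y$ has normal
crossings with the $E_i$. For small rational $\varepsilon>0$ consider
\[ \Bigl(X,\ \frac{1-\varepsilon}m\divi h+\varepsilon\Gamma\Bigr). \]
The divisors on $Y$ with nonpositive log discrepancy for this pair are exactly
the $E_i$ such that
\begin{equation}\label{eq.nonklt}
A(\ord_{E_i})=\ord_{E_i}(h)/m\quad\text{and}\quad
g(\ord_{E_i})\ge A(\ord_{E_i}).
\end{equation}
By the Koll\'ar--Shokurov theorem \cite[Theorem~5.48]{KM}, their union is
connected near the fibre over $x$. So the divisors of $\nu_1$ and $\nu_2$ are
joined by a chain of divisors satisfying \eqref{eq.nonklt}, each meeting the
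next.

The number $\ord_{E_i}(h)-M\ord_{E_i}(\fm)$ is negative at one end of the chain
and positive at the other. It cannot have strictly opposite signs on two
divisors that meet, because $((h)+\fm^M)\Oh_Y$ is invertible. Hence it vanishes
on some member $E$ of the chain. As $\ord_E(h)=mA(\ord_E)>0$, we have
$\ord_E(\fm)>0$. The valuation $\mu=\ord_E/\ord_E(\fm)$ lies in $\LC_x(h)$ and
has $\mu(h)=M$.

The inequality $g(\mu)\ge A(\mu)=M/m$ says that $\mu(\fa_k)/k\ge(c+q)M-s$. By
\eqref{eq.majorant},
\[ w(\mu)\ge qM-s-\frac{eM}{mk}>w(\nu_1). \qedhere \]
\end{proof}

\section{Generic limits and the unstable locus}\label{sec.limits}

We shall use the following semicontinuity theorem of Koll\'ar \cite{Kol} and of
de Fernex, Ein and Musta\c{t}\u{a} \cite[Theorem~1.4]{dFEM1}. Let $X$ be klt,
and let $E$ be a divisor with centre $x$ that computes $\lct(\fa)$. If an ideal
$\fb$ agrees with $\fa$ modulo $\{f\mid\ord_E(f)>\ord_E(\fa)\}$, then
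$\lct_x(\fb)=\lct_x(\fa)$.

We also use log resolutions and log discrepancies over the completion of a klt
local ring, for which we refer to \cite{dFEM2}. The valuations centred at the
closed point, and their log discrepancies, are the same for the ring and for
its completion.

\begin{theorem}\label{thm.closed}
For every tensor field $v$ on a normal complex variety $X$, the locus $\Uns(v)$
is Zariski closed.
\end{theorem}

\begin{proof}
The statement is local on $X$. In Corollary~\ref{cor.model}, the unstable locus
on $X$ is the image of the one on $X'$. So we may assume that $X$ is as in
Section~\ref{sec.places}.

Let $W$ be an irreducible component of the closure of $\Uns(v)$. Suppose that
$W$ is not the centre of a valuation of positive weight. We derive a
contradiction in four steps.

\smallskip
\emph{Step 1: the limit.}
The set $I$ of closed points of $W\cap\Uns(v)$ is dense in $W$. For $x\in I$,
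choose $h_x$ as in Proposition~\ref{prop.complement}. Fix an ultrafilter on $I$
containing the intersections of $I$ with all dense open subsets of $W$. The
words ``almost all'' refer to this ultrafilter.

The ultrapower $\K$ of $\C$ is an algebraically closed extension of $\C$. The
points $x\in I$ define a closed point $x_\infty\in X_\K$, lying over the generic
point of $W$. Embed $X$ in an affine space and lift each $h_x$ to a polynomial.
The Taylor coefficients of $h_x$ at $x$ then define an element $h_\infty$ of the
completed local ring $\widehat\Oh$ of $X_\K$ at $x_\infty$.

Every valuation $\xi$ on $X_\K$ with centre $x_\infty$ has $w(\xi)\le0$. Indeed,
$\xi$ is defined over a finitely generated extension of $\C$, so its restriction
to $\C(X)$ is trivial or divisorial. If $w(\xi)>0$, Definition~\ref{def.weight}
shows that the restriction is nontrivial and has positive weight. Its centre is
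$W$, against our assumption.

\smallskip
\emph{Step 2: specialization.}
For an integer $M\ge1$ put
\[ \fq_x=(h_x)+\fm_x^{M+1},\qquad\fq_\infty=(h_\infty)+\fm_\infty^{M+1}. \]
The second ideal has finite colength, so it is an ideal on $X_\K$. A log
resolution of $\fq_\infty\fm_\infty$, with all its strata, is defined over a
finitely generated $\C$-algebra $R\subset\K$. We take $R$ to contain the
coordinates of $x_\infty$ and the Taylor coefficients of $h_\infty$ up to order
$M$. The inclusion $R\subset\K$ gives a closed point of $\Spec R$ for almost all
$x$. Almost all of these points lie in any given dense open subset.

By generic smoothness we obtain, for almost all $x$, a log resolution of
$\fq_x\fm_x$ with the same cones of monomial valuations. The linear functions
$A(\xi)$, $\xi(\fm)$ and $\xi(\fq)$ on these cones are also the same. So is
$w$: by \eqref{eq.monomial} it is determined by the Newton polyhedra of finitely
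many functions along the strata, and these do not change under general
specialization.

The pairs $(X,\fq_x^{1/m})$ are lc, so $(X_\K,\fq_\infty^{1/m})$ is lc for every
$M$. It follows that $h_\infty\ne0$, and that $A(\xi)\ge\xi(h_\infty)/m$ for
every $\xi$ with centre $x_\infty$.

\smallskip
\emph{Step 3: the limit pair has an lc place of maximal weight.}
Take a log resolution of $h_\infty\fm_\infty$ over $\Spec\widehat\Oh$, with
divisors $E_i$, and put $a_i=A(\ord_{E_i})-\ord_{E_i}(h_\infty)/m$. Each $E_i$
meets the closed fibre, which is a divisor. Applying the last inequality of
Step 2 to monomial valuations, we find that all $a_i\ge0$.

Let $\varepsilon\ge0$ be the least value of $a_i/\ord_{E_i}(\fm_\infty)$ over
the components of the closed fibre, and let $E$ attain it. Take $M$ with
$\ord_E(h_\infty)\le M\ord_E(\fm_\infty)$. Then
$(X_\K,\fq_\infty^{1/m}\fm_\infty^\varepsilon)$ is lc, and $E$ is an lc place.
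By Step 2, for almost all $x$ the pair $(X,\fq_x^{1/m}\fm_x^\varepsilon)$ is lc
and has an lc place $E_x$ with centre $x$ and
$\ord_{E_x}(h_x)<\ord_{E_x}(\fm_x^{M+1})$. After clearing denominators, the
semicontinuity theorem shows that $(X,h_x^{1/m}\fm_x^\varepsilon)$ is lc near
$x$. But $\LC_x(h_x)$ is not empty, so $\varepsilon=0$.

Thus $\LC_{x_\infty}(h_\infty)$ is not empty. It consists of the monomial
valuations with $\xi(\fm_\infty)=1$ in the cones spanned by the $E_i$ with
$a_i=0$. So it is the set of rational points of a finite union of rational
polyhedra, possibly unbounded.

Formula \eqref{eq.monomial} still holds for these valuations, in formal
coordinates $y_i$ at a closed point of the stratum. To see this, note that the
$y_i$ can be taken to be quotients of elements of $\widehat\Oh$. Since
$\xi(\fm_\infty)>0$, they are approximated to any order in $\xi$ by rational
functions on $X_\K$, and the proof of \eqref{eq.monomial} applies.

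Therefore $w$ is rational and piecewise linear on our polyhedra, with finitely
many pieces. By Step 1 it is at most $0$. Hence it attains its maximum
$w_0\le0$ at some $\nu\in\LC_{x_\infty}(h_\infty)$.

\smallskip
\emph{Step 4: the contradiction.}
Now take $M>\nu(h_\infty)$. For $x\in I$, and also for $x_\infty$, the elements
of $\LC_x(h_x)$ with $\xi(h_x)\le M$ are exactly the lc places of $\fq_x^{1/m}$
with $\xi(\fm_x)=1$ and $\xi(\fq_x)\le M$. They satisfy $\xi(\fq_x)=\xi(h_x)$,
and they are monomial on any log resolution of $\fq_x\fm_x$. So Step 2 gives a
point $x\in I$ such that:
\begin{enumerate}
\item some $\nu_1\in\LC_x(h_x)$ has $\nu_1(h_x)<M$ and $w(\nu_1)=w_0$;
\item every $\mu\in\LC_x(h_x)$ with $\mu(h_x)\le M$ has $w(\mu)\le w_0$.
\end{enumerate}
By the choice of $h_x$ there is $\nu_2\in\LC_x(h_x)$ with $w(\nu_2)>0$. By (2)
we have $\nu_2(h_x)>M$. Proposition~\ref{prop.concave} now produces a valuation
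that violates (2).

So every component $W$ is contained in $\Uns(v)$, and $\Uns(v)$ is closed.
\end{proof}

\section{Application to foliations}\label{sec.foliations}

Let $\sF$ be a foliation of rank $r\ge1$ on a normal variety $X$. Thus
$T_\sF\subseteq T_X$ is saturated and involutive, and
$\det T_\sF=\Oh(-K_\sF)$. Let $\Delta\ge0$ be a $\Q$-divisor with
$K_\sF+\Delta$ $\Q$-Cartier. On a smooth birational model $\pi\colon Y\to X$,
with induced foliation $\sF_Y$, the discrepancies are defined by
\[ K_{\sF_Y}=\pi^*(K_\sF+\Delta)+\sum_Ea(E;\sF,\Delta)E. \]

\begin{theorem}\label{thm.main}
The set of points of $X$ at which $(\sF,\Delta)$ is log canonical is Zariski
open.
\end{theorem}

\begin{proof}
We may assume that $l\Delta$ is integral and $l(K_\sF+\Delta)\sim0$ for some
$l\ge1$. On $X_{\reg}$ there are inclusions
\[ \Oh(-l(K_\sF+\Delta))\subseteq\Oh(-lK_\sF)\subseteq
(\textstyle\bigwedge^rT_X)^{\otimes l}\subseteq T_X^{\otimes rl}. \]
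So a generator of the first sheaf is a tensor field $v$ of order $rl$.

Let $E$ be a prime divisor on $Y$. At its generic point
$T_{\sF_Y}\cap T_Y(-\log E)$ is saturated in $T_Y(-\log E)$, and it has colength
$\epsilon(E)$ in $T_{\sF_Y}$. Its determinant is therefore
$\Oh(-K_{\sF_Y}-\epsilon(E)E)$. Since $v$ generates
$\pi^*\Oh(-l(K_\sF+\Delta))$, we get
\[ w(\ord_E)=-l\bigl(a(E;\sF,\Delta)+\epsilon(E)\bigr). \]
Hence the log canonical locus is $X\setminus\Uns(v)$, which is open by
Theorem~\ref{thm.closed}.
\end{proof}

The same formula and Proposition~\ref{prop.complement} show that, at a klt
point, log canonicity can be tested on divisors that can be extracted.

\begin{corollary}
Let $X$ be klt at a closed point $x$. Then $(\sF,\Delta)$ is log canonical in a
neighbourhood of $x$ if and only if $a(S;\sF,\Delta)\ge-\epsilon(S)$ for every
Koll\'ar component $S$ over $x$.
\end{corollary}

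\begin{remark}
Involutivity was not used. Both statements of this section hold for any nonzero
saturated subsheaf of $T_X$.
\end{remark}

\end{document}
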